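\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newcommand\bH{{\mathbf H}}
\newcommand\be{{\mathbf e}}
\newcommand\bs{{\mathbf s}}
\newcommand\bpi{{\boldsymbol\pi}}
\newcommand\BC{{\mathbb C}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\CH{{\mathcal H}}
\newcommand\CO{{\mathcal O}}
\newcommand\CR{{\mathcal R}}
\newcommand\Idch{{\mathbf 1}}
\newcommand\eu{{\mathrm{eu}}}
\newcommand\fix{{\mathrm{fix}}}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\refl{refl}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Deg{Deg}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\cox{cox}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\KZ{KZ}
\DeclareMathOperator\tr{tr}
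\DeclareMathOperator\rk{rk}
\DeclareMathOperator\val{val}
\DeclareMathOperator\len{length}
\newcommand\inv{^{-1}}
\newcommand\scal[2]{\langle#1,#2\rangle}
\title{Schur elements and Adams operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that the Schur elements of the Hecke algebras of all finite complex
reflection groups, with arbitrary parameters, are given by a single product
formula. Its exponents come from tensoring with the Adams operations of the
reflection representation. The same numbers form a symmetric matrix from
which we read the blocks and the number of simple modules of every complex
specialization of the Hecke algebra, and the number of finite-dimensional
simple modules of the rational Cherednik algebra. In particular we get closed
formulas for the generic degrees and for Lusztig's $a$-invariant, and a
uniform computation of the truncated Fourier transform at a Coxeter element.
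\end{abstract}
\maketitle

\subsection*{Introduction}
In \cite{Mic}, Michel deduces the theorem of Chapuy and Douvropoulos
\cite{CD} on weighted factorizations of a Coxeter element from the
Deligne-Lusztig combinatorics of spetses. The central computation is that of
the truncated Fourier transform at a Coxeter element, which comes down to
evaluating the generic degrees at a root of unity. It is done there group by
group, and Michel asks for a conceptual proof.

The difficulty is not special to that computation. Generic degrees are
quotients of Schur elements of Hecke algebras, and these have been determined
one family at a time: see \cite{GP} for Coxeter groups and
\cite{GIM,Malle1,Malle2,Mat} for the other groups. The uniform results known
to us, such as \cite[Theorem 3.5]{Rou}, describe the shape of the answer.
Here we give one formula for all groups and all parameters, whose only input
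is the character table with its power maps.

Let $W\subset\GL(V)$ be a finite reflection group, where $V$ is a complex
vector space of dimension $n$. A {\em parameter} is a conjugation invariant
function $c:\refl(W)\to\BC$ on the set of reflections. We write $c_\chi$ for
the scalar by which $\CR_c=\sum_sc_s(1-s)$ acts in $\chi\in\Irr(W)$. For a
reflecting hyperplane $H$, with fixator $W_H$ of order $e_H$, and for
$0\le j<e_H$, we put
$$k_{H,j}=\sum_{s\in W_H-\{1\}}c_s(1-\det(s)^j),\qquad
u_{H,j}=\exp\bigl(2i\pi(j+k_{H,j})/e_H\bigr).$$
The Hecke algebra $\CH_c$ is the quotient of the group algebra of the braid
group by the relations $\prod_j(\bs-u_{H,j})=0$, where $\bs$ is a braid
reflection around $H$. Every complex specialization of the generic Hecke
algebra is of this form after rescaling the generators, which does not affectSchur elements. The monodromy of the connection
$d+\sum_sc_s(1-s)\,d\alpha_s/\alpha_s$, where $\alpha_s$ is an equation of
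$V^s$, deforms each $\chi$ into a character $\chi_c$ of $\CH_c$ \cite{BMR}.
The {\em Schur elements} are the entire functions $S_\chi(c)$ such that the
canonical trace is $\tau=\sum_\chi\chi_c/S_\chi(c)$.

When $c$ is a constant $\nu$ we get the spetsial algebra, with
$q=\exp(-2i\pi\nu)$. Then $c_\chi=\nu\cox_\chi$, where $\cox_\chi$ is the
Coxeter number of $\chi$, and the generic degree is
$\Deg\chi=S_\Idch/S_\chi$.

For $m\in\BZ$ let $p_m$ be the virtual character $w\mapsto\tr(w^m\mid V^*)$.
Let $N$ be a positive multiple of the exponent of $W$, and put
$\be(a)=\exp(2i\pi a/N)$.

\begin{theorem}\label{product}
For any finite complex reflection group $W$ and any $\chi\in\Irr(W)$,
$$S_\chi(c)=\frac{|W|}{\chi(1)}\prod_{\psi\in\Irr(W)}\ \prod_{m=1}^{N-1}
\left(\frac{1-\be(m+c_\chi-c_\psi)}{1-\be(m)}\right)
^{\scal{\chi p_m}\psi\,\psi(1)/\chi(1)}.$$
\end{theorem}

This is an identity of analytic functions of $c$, the powers being those
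equal to $1$ at $c=0$. All exponents become integers when both sides are
raised to the power $\chi(1)$.

The same multiplicities govern the non-semisimple case. Fix $c$, and define a
matrix $M$ indexed by $\Irr(W)$ by
$$M_{\chi,\psi}=\begin{cases}\scal{\chi p_m}\psi&
\text{if $m=c_\psi-c_\chi$ is an integer,}\\0&\text{otherwise.}\end{cases}$$
It is integral and symmetric, with diagonal entries $n$, and we view it as an
operator on class functions. The {\em defect} $d_\chi$ is the order of
vanishing of $S_\chi((1+t)c)$ at $t=0$. By Theorem \ref{product},
\begin{equation}\label{defect}
(n+d_\chi)\,\chi(1)=\sum_\psi M_{\chi,\psi}\,\psi(1).
\end{equation}
Let $D$ be the diagonal matrix of the defects and put $A=D+n-M$. We identify
the Grothendieck group of the category $\CO$ of the rational Cherednik
algebra $\bH_c$ with $\BZ\Irr(W)$ by means of the standard modules.

\begin{theorem}\label{matrix}
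Let $W$ be any finite complex reflection group and $c$ any parameter.
\begin{itemize}
\item[(a)] The blocks of $\CH_c$ are the connected components of the graph on
$\Irr(W)$ which joins $\chi$ and $\psi$ when $M_{\chi,\psi}\ne0$.
\item[(b)] The matrix $M$ is positive semidefinite, and the classes of the
finite-dimensional simple $\bH_c$-modules form a basis of its kernel. Their
number is thus $\dim\ker M$.
\item[(c)] The eigenvalues of $A$ are nonnegative integers, and the columns
of the decomposition matrix of $\CH_c$ form a basis of its kernel. The number
of simple $\CH_c$-modules is thus $\dim\ker A$.
\end{itemize}
\end{theorem}

For $G(e,1,n)$ these three questions were solved, by methods special to this
series, in \cite{LM}, \cite{SV} and \cite{AM} respectively. The paper
\cite{SV} proves a conjecture of Etingof \cite{Eti}, and $A$ plays for a
general group a role like that of the Casimir operator used there. For
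Coxeter groups the answers were obtained case by case, see
\cite{BEG,GJ,LS}. We know of no earlier formula valid for all groups.

The proofs take place in a one-parameter deformation of $\CO$, and have three
steps.
\begin{itemize}
\item A Koszul complex gives a Jantzen sum formula, whose coefficients are
entries of $M$.
\item The operator $A$ sends the class of a projective object to that of its
largest quotient killed by the Knizhnik-Zamolodchikov functor. This gives
\eqref{defect}, and then Theorem \ref{product}.
\item The kernel of $M$ is found from the poles of graded traces, and that of
$A$ by parabolic restriction.
\end{itemize}
The last section answers the question of Michel, for all irreducible groups.

One ingredient depends on the classification. We use that the generic Hecke
algebra is free of rank $|W|$ and has a canonical symmetrizing trace, in the
sense of \cite[\S2]{BMM}. This is classical for Coxeter groups, and is now
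known for all groups; see \cite{CCPP}, where the proof is completed. No other
case-by-case argument is used.

\subsection*{Cherednik algebras}
The induction which proves Theorem \ref{matrix}(c) leaves the class of
reflection groups. So we consider a finite group $G\subset\GL(V)$ which
contains $W$ as a normal subgroup and fixes $c$; the main case is $G=W$. We
define $p_m$, $N$, $c_\chi$ and $M$ for $G$ as we did for $W$. The function
$\fix(w)=\dim V^w$ satisfies
\begin{equation}\label{fix}
N\,\fix=p_0+p_1+\dots+p_{N-1},\qquad p_0=n.
\end{equation}

Let $R=\BC[[t]]$, with fraction field $K$. Let $\bH$ be the quotient of
$R\otimes T(V\oplus V^*)\rtimes G$ by the relations $[x,x']=[y,y']=0$ and
\begin{equation}\label{relation}
[y,x]=\scal yx-(1+t)\sum_{s\in\refl(W)}c_s\scal y{x-sx}\,s
\end{equation}
for $x,x'\in V^*$ and $y,y'\in V$. We put $\bH_c=\bH/t\bH$. Let $\CO_R$ be
the category of finitely generated $\bH$-modules on which $V$ is locally
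nilpotent; its objects killed by $t$ form the category $\CO$. For
$\chi\in\Irr(G)$ we have the standard and costandard modules
$$\Delta(\chi)=\bigoplus_{m\ge0}R\otimes S^mV^*\otimes\chi,\qquad
\nabla(\chi)=\bigoplus_{m\ge0}R\otimes\Hom(S^mV,\chi),$$
with the obvious action of $V^*$ on the first and of $V$ on the second. If
$(x_i)$ and $(y_i)$ are dual bases, the Euler element
$\eu=\sum_ix_iy_i+(1+t)\CR_c$ acts on their $m$-th summands by
$m+(1+t)c_\chi$.

We use the following facts from \cite[\S2 and \S5]{GGOR}; see also
\cite[\S5]{Rou}.
\begin{itemize}
\item $\CO_R$ is a highest weight category over $R$. Number the $\chi$ by
increasing real part of $c_\chi$. A projective object $P$ has a filtration
with $P_i/P_{i-1}\simeq\Delta(\chi_i)\otimes E_{\chi_i}(P)$, where the
$E_\chi(P)$ are free $R$-modules. We have
$\Ext^j(\Delta(\chi),\nabla(\psi))=R$ if $j=0$ and $\chi=\psi$, and it is $0$
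otherwise.
\item Over $K$ the category is split semisimple, with simple objects
$K\Delta(\chi)$. The canonical map $\Delta(\chi)\to\nabla(\chi)$ is an
isomorphism over $K$. Modulo $t$ its image is the simple module $L(\chi)$.
\item For $G=W$, let $\CH_R$ be the Hecke algebra over $R$ with parameter
$(1+t)c$. There is an exact functor $\KZ$ from $\CO_R$ to $\CH_R$-modules,
which sends $\Delta(\chi)$ to a lattice of character $\chi_{(1+t)c}$. It is
represented by a projective object which it sends to $\CH_R$, it is fully
faithful on projectives, and it induces a bijection on blocks. For $X\in\CO$
the dimension of $\KZ(X)$ is the rank of $X$ over $\BC[V]$.
\end{itemize}

An object $X$ of finite length has a class $[X]\in\BZ\Irr(G)$, normalized by
$[\Delta(\chi)/t]=\chi$. If $[X]=\sum_\chi a_\chi\chi$ and the $X_a$ are the
generalized eigenspaces of $\eu$, then
\begin{equation}\label{character}
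\det(1-uw\mid V^*)\sum_a\tr(w\mid X_a)\,u^a
=\sum_\chi a_\chi u^{c_\chi}\chi(w).
\end{equation}
For $P$ projective we put $[P]=[P/t]=\sum_\chi\rk E_\chi(P)\,\chi$. Then
$\len\Hom(P,X)=\scal{[P]}{[X]}$, so the classes of the $L(\chi)$ and of their
projective covers $P(\chi)$ are dual bases.

The rank over $\BC[V]$ of an object $X$ of finite length is $[X](1)$. We call
$X$ {\em small} if this rank is $0$, and we denote by $F$ the complex span of
the classes of the small simple modules. Let $P^\circ$ be the projective
object in which $P(\chi)$ has multiplicity $[L(\chi)](1)$. Its class is the
regular character, and for $G=W$ it represents $\KZ$. For $Q$ projective, let
$Q^\circ$ be the sum of the images of the morphisms $P^\circ\to Q$. The
quotient $Q/Q^\circ$ vanishes over $K$, so it has finite length, and it is
the largest small quotient of $Q$.

\subsection*{Sum formula}
Put $J\chi=\sum_\psi M_{\chi,\psi}\psi$, where the sum is over the $\psi$
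such that $c_\psi-c_\chi\in\BZ_{>0}$. Thus $M=n+J+{}^t\!J$. The homotopy used
in the next proof comes from \cite{DJO} and \cite{DO}. For the cyclotomic
$q$-Schur algebras of $G(e,1,n)$ a sum formula is given in \cite{JM}.

\begin{proposition}\label{sum}
For any $\chi\in\Irr(G)$ we have $[\nabla(\chi)/\Delta(\chi)]=J\chi$.
\end{proposition}
\begin{proof}
On $K\Delta(\chi)\otimes\Lambda V^*$ consider the two Koszul differentials
$$d=\sum_iy_i\otimes(x_i\wedge\cdot),\qquad
\partial=\sum_ix_i\otimes\iota_{y_i}.$$
They commute with $G$ and preserve the total degree. Since $1-s$ has rank one
on $V^*$, the derivation of $\Lambda V^*$ which extends it is again $1-s$. So
in exterior degree $k$ the relation \eqref{relation} gives
$$\begin{aligned}
d\partial+\partial d&=\sum_ix_iy_i\otimes1+k-(1+t)\sum_sc_s\,s\otimes(1-s)\\
&=\eu\otimes1+k-(1+t)\sum_sc_s(1-s\otimes s).
\end{aligned}$$

Fix $m>0$ and $\psi\in\Irr(G)$. Let $X^k\subset Y^k$ be the multiplicity
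spaces of $\psi$ in $\Delta(\chi)_{m-k}\otimes\Lambda^kV^*$ and in
$\nabla(\chi)_{m-k}\otimes\Lambda^kV^*$. On them $d\partial+\partial d$ is the
scalar $\gamma=m+(1+t)(c_\chi-c_\psi)$. Its valuation is $1$ if
$c_\psi-c_\chi=m$, and $0$ otherwise. The complexes $(X,\partial)$ and
$(Y,d)$ are exact, being summands of positive degree of a Koszul resolution
and of the dual of one.

Let $Z^k$ be the kernel of $\partial$ on $X^k$. We have $\partial d=\gamma$
on $Z^k$. Hence the sum $X'^k=Z^k+dZ^{k-1}$ is direct, the complex $(X',d)$
is exact, and $\partial$ induces an isomorphism
$X^k/X'^k\simeq Z^{k-1}/\gamma Z^{k-1}$. As $Y/X'$ is an exact complex of
finite length, and $\rk X^k=\rk Z^k+\rk Z^{k-1}$, we get
$$\begin{aligned}
\sum_k(-1)^k\len(Y^k/X^k)&=\val(\gamma)\sum_k(-1)^k\rk Z^k\\
&=\val(\gamma)\sum_k(-1)^{k-1}k\rk X^k=\val(\gamma)\scal{\chi p_m}\psi.
\end{aligned}$$
The last equality is Newton's identity
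$p_m=\sum_k(-1)^{k-1}k\,S^{m-k}V^*\otimes\Lambda^kV^*$. The alternating sum
of lengths is the coefficient of $u^{c_\chi+m}\psi$ in \eqref{character} for
the module $\nabla(\chi)/\Delta(\chi)$. This module is zero in degree $0$,
whence the proposition.
\end{proof}

The blocks follow by the argument of Lyle and Mathas \cite{LM}. For $G=W$ the
next statement is Theorem \ref{matrix}(a).

\begin{corollary}\label{blocks}
The blocks of $\CO$ are the connected components of the graph of $M$.
\end{corollary}
\begin{proof}
By Proposition \ref{sum}, $J\chi$ involves only characters of the block of
$\chi$. So each component lies in a block.

For the converse it suffices to show that $\chi'$ is connected to $\chi$
whenever $L(\chi')$ is a composition factor of $\Delta(\chi)/t$. We use
descending induction on the real part of $c_\chi$. The radical of
$\Delta(\chi)/t$ is the kernel of $\Delta(\chi)/t\to\nabla(\chi)/t$, so it is
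isomorphic to the kernel of $t$ on $\nabla(\chi)/\Delta(\chi)$. Thus, if
$\chi'\ne\chi$, the module $L(\chi')$ occurs in $J\chi$. It then occurs in
some $\Delta(\psi)/t$ with $M_{\chi,\psi}\ne0$ and $c_\psi-c_\chi>0$, and the
induction applies.
\end{proof}

\subsection*{Defects}
In this section we assume that $S_\psi((1+t)c)$ depends only on the $G$-orbit
of $\psi\in\Irr(W)$. This is no condition when $G=W$, which is the only case
used to prove Theorem \ref{product}; that theorem then shows that the
assumption always holds. For $\chi\in\Irr(G)$ put
$$\theta_\chi=\sum_{\psi\in\Irr(W)}\scal{\Res^G_W\chi}\psi\big/S_\psi((1+t)c),
\qquad d_\chi=-\val\theta_\chi.$$
By Clifford theory $d_\chi$ is the defect of any constituent of
$\Res^G_W\chi$. We define $D$ and $A=D+n-M=D-J-{}^t\!J$ as before.

Let $P$ and $Q$ be projective. The submodule $P_i$ is the intersection of $P$
with a sum of isotypic components of $KP$. So a morphism $P\to Q$ respects
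the filtrations, and induces maps $E_\chi(P)\to E_\chi(Q)$.

\begin{lemma}\label{index}
The map $\Hom(P,Q)\to\bigoplus_\chi\Hom_R(E_\chi(P),E_\chi(Q))$ is injective,
with cokernel of length $\scal{[P]}{J[Q]}$.
\end{lemma}
\begin{proof}
Filter the source by the $\Hom(P,Q_i)$ and the target by its partial sums.
The orthogonality of standard and costandard modules gives
$\Hom(P,\nabla(\chi))=E_\chi(P)^*$. As $P$ is projective, the graded pieces
of our map are the inclusions
$$\Hom(P,\Delta(\chi))\otimes E_\chi(Q)\subset
\Hom(P,\nabla(\chi))\otimes E_\chi(Q).$$
By Proposition \ref{sum} they have colength
$\scal{[P]}{J\chi}\rk E_\chi(Q)$. We sum over $\chi$.
\end{proof}

For an endomorphism $f$ of $KP$, put
$\Theta(f)=\sum_\chi\theta_\chi\tr(f\mid KE_\chi(P))$. The next lemma is the
Tate duality for lattices over a symmetric algebra (see \cite{EGKL}), carried
over to $\CO_R$.

\begin{lemma}\label{duality}
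The pairing $(f,g)\mapsto\Theta(gf)$ is a perfect pairing
$\Hom(P,Q^\circ)\times\Hom(Q,P)\to R$.
\end{lemma}
\begin{proof}
Suppose first $G=W$, and put $X=\KZ(P)$ and $Y=\KZ(Q)$. The elements of
$\Hom(P,Q^\circ)$ are the morphisms which factor through a power of
$P^\circ$. So $\KZ$ identifies this module with the span of the maps
$f_{\varphi,y}:x\mapsto\varphi(x)y$, where $y\in Y$ and
$\varphi\in\Hom_{\CH_R}(X,\CH_R)$.

Let $g:KY\to KX$ be a morphism. By the cyclicity of traces,
$\Theta(gf_{\varphi,y})$ is the value of $\Theta$ on the right multiplication
by $\varphi(g(y))$ in $K\CH_R$, that is $\tau(\varphi(g(y)))$. As $\tau$ is
symmetrizing, $\tau\circ\varphi$ runs over $\Hom_R(X,R)$. So $g$ pairs
integrally with all the $f_{\varphi,y}$ if and only if $g(Y)\subset X$, that
is, if and only if $g$ comes from $\Hom(Q,P)$.

For general $G$, the objects $P$ and $Q$ stay projective when restricted to
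$W$. The submodule $Q^\circ$ is the same for both groups, since it is
characterized by its quotient. By our assumption the perfect pairing for $W$
is $G$-invariant. It thus stays perfect on $G$-invariants, where it is the
pairing of the statement.
\end{proof}

\begin{proposition}\label{quotient}
For any projective object $Q$ we have $[Q/Q^\circ]=A[Q]$. In particular the
image of $A$ lies in $F$, and \eqref{defect} holds.
\end{proposition}
\begin{proof}
The pairing $\Theta(gf)$ between
$\bigoplus_\chi\Hom_R(E_\chi(P),E_\chi(Q))$ and the same module with $P$ and
$Q$ exchanged has a discriminant of valuation $-\scal{[P]}{D[Q]}$. By Lemma
\ref{index}, the valuation of its discriminant on $\Hom(P,Q)\times\Hom(Q,P)$
is
$$-\scal{[P]}{D[Q]}+\scal{[P]}{J[Q]}+\scal{[Q]}{J[P]}=-\scal{[P]}{A[Q]}.$$
On $\Hom(P,Q^\circ)\times\Hom(Q,P)$ this valuation is $0$ by Lemma
\ref{duality}. Hence $\len\Hom(P,Q/Q^\circ)=\scal{[P]}{A[Q]}$ for every $P$,
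which is the first assertion. The $[Q]$ span the class functions, whence the
second. Finally, for $Q=P^\circ$ we find that $A$ kills the regular
character, and this is \eqref{defect}.
\end{proof}

\subsection*{Schur elements}
In this section $G=W$. Formula \eqref{defect} gives the zeros of $S_\chi$,
and it remains to determine a monomial factor. We call $c$ {\em real}
(resp.\ {\em rational}) if all the $k_{H,j}$ are. The $k_{H,j}$ with $j\ne0$,
for $H$ up to conjugacy, are coordinates on the space of parameters, and
$c_\chi$ is a rational linear combination of them.

Let $\bpi$ be the full twist, which acts in $\chi_c$ by
$\exp(2i\pi c_\chi)$. We recall from \cite[\S2]{BMM} that $\tau$ is defined
over $\BZ[u_{H,j}^{\pm1}]$, that it specializes to the usual form on $\BC W$,
and that for any braid $b$
\begin{equation}\label{bmm}
\tau(b\inv)^\vee=\tau(b\bpi)/\tau(\bpi),
\end{equation}
where $\vee$ inverts the $u_{H,j}$. The next lemma restates the
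palindromicity of Schur elements of \cite{BMM}.

\begin{lemma}\label{phase}
For $c$ real and near $0$ we have
$\bigl(S_\chi/\overline{S_\chi}\bigr)^{\chi(1)}
=\exp\bigl(-2i\pi\sum_sc_s\chi(s)\bigr)$.
\end{lemma}
\begin{proof}
Taking $b=1$ and $b=\bpi\inv$ in \eqref{bmm} shows that $\tau(1)=1$ and that
$\tau(\bpi)$ is a unit. So $\tau(\bpi)$ is the exponential of a linear form
in $c$. To first order,
$$\tau(\bpi)-\tau(1)=2i\pi\sum_\chi\frac{\chi(1)^2}{|W|}c_\chi
=2i\pi\sum_sc_s,$$
so $\tau(\bpi)=\exp(2i\pi\sum_sc_s)$.

For $c$ real, $\vee$ specializes to complex conjugation. For $c$ near $0$ the
character $b\mapsto\overline{\chi_c(b\inv)}$ of the semisimple algebra
$\CH_c$ is close to $\chi$, so it equals $\chi_c$. Comparing the coefficients
of $\chi_c(b)$ in \eqref{bmm} gives
$S_\chi/\overline{S_\chi}=\exp(2i\pi c_\chi)/\tau(\bpi)$, whence the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
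Let $\Pi(c)$ be the $\chi(1)$-th power of the right-hand side. As both sides
are analytic, it is enough to prove that
$g(\nu)=S_\chi(\nu c)^{\chi(1)}/\Pi(\nu c)$ is identically $1$ when $c$ is
rational. We have $g(0)=1$.

The factor $1-\be(m+\nu(c_\chi-c_\psi))$ vanishes at $\nu=1$ exactly when
$c_\psi-c_\chi\in m+N\BZ$, and this zero is simple. The missing value $m=0$
does not matter, since $\scal{\chi p_0}\psi=0$ for $\psi\ne\chi$. So the
order of $\Pi(\nu c)$ at $\nu=1$ is
$\sum_{\psi\ne\chi}M_{\chi,\psi}\psi(1)$, which is $\chi(1)d_\chi$ by
\eqref{defect}. Applying this to all nonzero complex multiples of $c$, we see
that $g$ has neither zeros nor poles.

Schur elements are integral over $\BZ[u_{H,j}^{\pm1}]$. So $g$ is algebraic
over the field $\BC(\exp(2i\pi\nu/\ell))$ for some integer $\ell$. Its
translates by $\ell\BZ$ are roots of one polynomial, so after enlarging
$\ell$ we may assume that $g$ has period $\ell$. It is then a rational
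function of $\exp(2i\pi\nu/\ell)$ without zeros or poles in $\BC^\times$.
Thus $g(\nu)=\exp(2i\pi a\nu)$ with $a$ rational.

Finally, for $c$ real, the quotient of
$(1-\be(m+c_\chi-c_\psi))/(1-\be(m))$ by its complex conjugate is
$\be(c_\chi-c_\psi)$. Using \eqref{fix} we get
$\Pi/\overline\Pi=\exp(2i\pi\sigma)$, where
$$\begin{aligned}
\sigma&=\sum_\psi\scal{\chi\,\fix}\psi\,\psi(1)(c_\chi-c_\psi)
=(\chi\,\fix)(c_\chi-\CR_c)\\
&=nc_\chi\chi(1)-\sum_sc_s\bigl(n\chi(1)-(n-1)\chi(s)\bigr)
=-\sum_sc_s\chi(s).
\end{aligned}$$
By Lemma \ref{phase}, $g(\nu)$ is real for small real $\nu$. Hence $a=0$.
\end{proof}

For example, let $W$ be cyclic of order $N$ and $\chi=\det^j$. Then
$\chi p_m=\det^{j-m}$, and we recover
$S_\chi=\prod_{l\ne j}(1-u_{H,j}/u_{H,l})$. For $W=\mathfrak S_3$ and
$\chi=V$, take $N=6$. The trivial and sign characters both occur with
exponent $1/2$ for $m=1,2,4,5$, and we get
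$$S_V=3\Bigl(\frac{1+q\inv+q^{-2}}3\Bigr)^{1/2}
\Bigl(\frac{1+q+q^2}3\Bigr)^{1/2}=q\inv+1+q.$$

Let $a_\chi$ and $A_\chi$ be the valuation and the degree in $q$ of
$\Deg\chi$. It is shown in \cite{Mic} that $a_\chi+A_\chi=\cox_\chi$. We can
now compute each term.

\begin{corollary}\label{afunction}
For any complex reflection group $W$ and any $\chi\in\Irr(W)$,
$$a_\chi=\sum_{\psi\,:\,\cox_\psi<\cox_\chi}(\cox_\chi-\cox_\psi)\,
\frac{\psi(1)}{\chi(1)}\,\scal{\chi\,\fix}\psi.$$
For a Coxeter group with a weight function $L$, viewed as a parameter, the
same formula with $L_\psi$ in place of $\cox_\psi$ throughout gives Lusztig's
$a$-invariant.
\end{corollary}
\begin{proof}
We have $\be(m+c_\chi-c_\psi)=\be(m)q^{(\cox_\psi-\cox_\chi)/N}$. By Theorem
\ref{product} and \eqref{fix}, the displayed sum is $-\val_qS_\chi$. It
vanishes for $\chi=\Idch$, since $\cox_\psi\ge0$ for all $\psi$. In the
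second case we take $c=\nu L$, and the $a$-invariant is $-\val_qS_\chi$ by
definition.
\end{proof}

\subsection*{Finite-dimensional modules}
We return to a general $G$, and fix a block. We may choose $\kappa\in\BC$
such that, for each $\chi$ in the block, $m_\chi=c_\chi-\kappa$ is an integer
and each scalar $\lambda\in G$ acts in $\chi$ by $\lambda^{-m_\chi}$. Indeed
this can be arranged for one $\chi$, and it propagates along the graph of $M$
because $p_m(\lambda w)=\lambda^{-m}p_m(w)$.

Let $\tilde G=G\mu_N\subset\GL(V)$, where $\mu_N$ is the group of $N$-th
roots of unity. We extend each $\chi$ of the block to $\tilde G$ by
$\tilde\chi(\lambda w)=\lambda^{-m_\chi}\chi(w)$. By linearity this defines
$\tilde\phi$ for $\phi$ in the span of the block.

\begin{lemma}\label{elliptic}
For $\phi$ in the span of the block,
$\scal{M\phi}\phi=N\scal{\fix\,\tilde\phi}{\tilde\phi}$. Hence $M$ is
positive semidefinite, and $M\phi=0$ if and only if $\tilde\phi$ vanishes on
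every element of $\tilde G$ which fixes a nonzero vector.
\end{lemma}
\begin{proof}
Averaging over $\mu_N$ shows that $\scal{\tilde\chi p_j}{\tilde\psi}$ is
$\scal{\chi p_j}\psi$ if $j\equiv m_\psi-m_\chi\pmod N$, and is $0$
otherwise. We conclude by \eqref{fix}.
\end{proof}

We now prove Theorem \ref{matrix}(b). The reduction of a trace to its values
on the group is modelled on that of Konstein and Vasiliev \cite{KV}. Graded
traces are studied as a differential system in \cite{KMP}.

\begin{proposition}\label{finite}
The kernel of $M$ is spanned by the classes of the finite-dimensional simple
modules.
\end{proposition}
\begin{proof}
We work in our block, and grade its simple modules by the eigenvalues of
$\eu-\kappa$. The algebra $\bH_c$ is graded with $V^*$ in degree $1$ and $V$
in degree $-1$. Let $\phi=\sum_\chi a_\chi\chi=\sum_Lb_L[L]$. For
$z\in\bH_c$ of degree $0$, put
$$T(z)=\sum_Lb_L\sum_m\tr(z\mid L_m)\,u^m,$$
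and let $T$ vanish in the other degrees. Then $T(zz')=u^{\deg z}T(z'z)$ for
$z$ homogeneous, and $T(\eu\,z)=(u\partial_u+\kappa)T(z)$. By
\eqref{character},
$$T(w)=\sum_\chi a_\chi u^{m_\chi}\chi(w)\Big/\det(1-uw\mid V^*).$$
The numerator has the value $\tilde\phi(\lambda\inv w)$ at
$u=\lambda\in\mu_N$. If $\phi$ is the class of a finite-dimensional module
then $T(w)$ is a Laurent polynomial, so $M\phi=0$ by Lemma \ref{elliptic}.

Assume conversely that $M\phi=0$. Given $w$, choose the dual bases so that
$wy_i=\lambda_iy_i$. For $z\in\bH_c$, the trace property gives
\begin{equation}\label{reduction}
T(x_izw)=\frac u{\lambda_i-u}T([z,x_i]w),\qquad
T(y_izw)=\frac{\lambda_i}{u-\lambda_i}T([z,y_i]w).
\end{equation}
Filter $\bH_c$ by the length of words in $V\oplus V^*$. By induction on the
length, every $T(z)$ is a combination of the $T(w)$ with coefficients in the
ring of rational functions whose poles, on the projective line, all lie in
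$\mu_N$. We will show that no $T(z)$ has a pole at a given
$\lambda\in\mu_N$.

Let $U_w=\ker(w-\lambda)\subset V$ and $r(w)=\dim U_w$. We identify $U_w^*$
with the $\lambda\inv$-eigenspace of $w$ in $V^*$. We first note that
\begin{equation}\label{drop}
r(sw)<r(w)\quad\text{if $\scal y{x-sx}\ne0$ for some $y\in U_w$ and
$x\in U_w^*$.}
\end{equation}
Indeed, for $v\in U_{sw}$ the vector $(w-\lambda)v=(1-s)wv$ lies on the root
line of $s$ and is killed by $x$. As $x$ does not vanish on that line, this
vector is zero. So $U_{sw}\subset U_w\cap V^s$, and this space does not
contain $y$.

Suppose that some $T(w)$ has a pole at $\lambda$. Let $k>0$ be the highest
order of these poles, and choose $w$ attaining it with $r(w)$ minimal. By
\eqref{reduction},
$$(u\partial_u+\kappa)T(w)=T(\CR_cw)
+\sum_i\frac u{\lambda_i-u}T([y_i,x_i]w).$$
When $\lambda_i=\lambda$, the functions $T([y_i,x_i]w)$ and $T(w)$ have the
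same term in $(u-\lambda)^{-k}$, by \eqref{relation} and \eqref{drop}.
Comparing the terms in $(u-\lambda)^{-k-1}$ thus gives $k=r(w)$. In
particular $r(w)>0$, so the numerator of $T(w)$ vanishes at $\lambda$ by
Lemma \ref{elliptic}. Its denominator vanishes to order $r(w)$, so $k<r(w)$,
a contradiction.

Let $\overline T$ be $T$ modulo the functions regular at $\lambda$. We prove
that $\overline T(zw)=0$ for all words $z$ of length $\ell$, by induction on
$\ell$ and then on $r(w)$. We have just treated $\ell=0$. For $\ell>0$, the
first induction shows that $z\mapsto\overline T(zw)$ is a linear map on
$S^\ell(V\oplus V^*)$. By \eqref{reduction} it kills the multiples of $x_i$
and of $y_i$ when $\lambda_i\ne\lambda$. So it factors through a map $\rho$
on $S^\ell(U_w\oplus U_w^*)$.

For $x\in U_w^*$ and $y\in U_w$, the element $xy$ has degree $0$ and commutes
with $w$, so $T([xy,z]w)=0$. Take for $z$ a word of length $\ell$ in
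$U_w\oplus U_w^*$, and expand the commutator by \eqref{relation}. We get the
natural action of $x\otimes y\in\mathfrak{gl}(U_w)$ on $z$, plus terms $z's$
with $z'$ of length $\ell$ and $s$ as in \eqref{drop}. These terms contribute
$0$ by the second induction. So $\rho$ is $\mathfrak{gl}(U_w)$-invariant, and
is determined by its values on the invariants of $S^\ell(U_w\oplus U_w^*)$.
These are zero for $\ell$ odd, and are spanned by the image of
$\eu^{\ell/2}$ for $\ell$ even. Since
$\overline T(\eu^{\ell/2}w)=(u\partial_u+\kappa)^{\ell/2}\overline T(w)=0$,
we get $\rho=0$.

So every $T(z)$ is a Laurent polynomial. Its degree is bounded independently
of $z$, since the coefficients in \eqref{reduction} are regular at infinity.
Thus for $m$ large we have $\sum_Lb_L\tr(z\mid L_m)=0$ for all $z$ in the
degree $0$ subalgebra $\bH_c^0$. The nonzero $L_m$ are simple
$\bH_c^0$-modules. They are pairwise non-isomorphic, as $L$ is the unique
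graded simple quotient of $\bH_c\otimes_{\bH_c^0}L_m$. By the linear
independence of characters, $b_L=0$ for every infinite-dimensional $L$.
\end{proof}

\subsection*{Simple modules of the Hecke algebra}
Let $v\in V$, with stabilizer $G'$ in $G$. By Steinberg's theorem
$W\cap G'$ is a reflection group, so our constructions apply to $G'$ acting
on $V/V^{G'}$. We mark the resulting objects with a prime.

Bezrukavnikov and Etingof \cite[\S3]{BE} define, for any finite linear group,
an exact functor $\Res:\CO\to\CO'$ by completing at $v$. It has an exact
right adjoint, so it preserves projectives, and it induces $\Res^G_{G'}$ on
classes. The isomorphism of completed algebras which defines it is given by
formulas polynomial in the parameter. So the same construction gives an exact
$R$-linear functor on the objects of finite length of $\CO_R$. It preserves
the rank, hence sends small objects to small objects.

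\begin{lemma}\label{restriction}
We have $\Res^G_{G'}\circ A=A'\circ\Res^G_{G'}$.
\end{lemma}
\begin{proof}
Let $Q$ be projective, and let $Q'$ be the projective object lifting
$\Res(Q/t)$. For any $k$, the map $Q'\to\Res(Q/t)$ lifts to a surjection
$Q'/t^k\to\Res(Q/t^k)$, which is an isomorphism since the lengths agree. For
$Q=P^\circ$, the class of $Q'$ is a multiple of the regular character, so
$Q'$ is a power of $P'^\circ$.

For general $Q$, choose $k$ such that $t^k$ kills $Q/Q^\circ$ and
$Q'/Q'^\circ$. Reduce an exact sequence $(P^\circ)^a\to Q\to Q/Q^\circ\to0$
modulo $t^k$ and apply $\Res$. We find that $\Res(Q/Q^\circ)$ is the quotient
of $Q'$ by a submodule of $Q'^\circ$. As this quotient is small, it is
$Q'/Q'^\circ$. We conclude by Proposition \ref{quotient}.
\end{proof}

\begin{proposition}\label{positive}
The eigenvalues of $A$ on $F$ are positive integers.
\end{proposition}
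\begin{proof}
We use induction on $n$; for $n=0$ we have $F=0$. Let $\phi\in F$ be an
eigenvector, with eigenvalue $\alpha$. We may assume that $\phi$ lies in the
span of one block. If $M\phi=0$ then $\alpha$ is an eigenvalue of $D+n$, so
it is a positive integer.

Otherwise we pass to $\tilde G$. Letting $\lambda\in\mu_N$ act by
$\lambda^{-m}$ in degree $m$ turns $\Delta(\chi)/t$ into
$\Delta(\tilde\chi)/t$, and preserves its submodules. So each simple module
$L$ of the block extends to a module of class $\widetilde{[L]}$, and
$\tilde\phi$ lies in the space $F$ for $\tilde G$. Averaging over $\mu_N$ as
in Lemma \ref{elliptic} shows that $\phi\mapsto\tilde\phi$ commutes with $M$.
It commutes with $D$ by definition. So $A\tilde\phi=\alpha\tilde\phi$.

By Lemma \ref{elliptic} there is $v\ne0$ such that the restriction of
$\tilde\phi$ to the stabilizer $G'$ of $v$ in $\tilde G$ is not zero. This
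restriction lies in $F'$, and by Lemma \ref{restriction} it is an eigenvector
of $A'$ for $\alpha$. Since $\dim V/V^{G'}<n$, the induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}(c)]
The matrix $A$ is real symmetric, and its image is $F$ by Propositions
\ref{quotient} and \ref{positive}. So its eigenvalues are nonnegative
integers and its kernel is $F^\perp$. A basis of $F^\perp$ is formed by the
classes $[P(\psi)]=\sum_\chi[\Delta(\chi)/t:L(\psi)]\,\chi$ with $L(\psi)$
not small. For these $\psi$ the $\KZ(L(\psi))$ are the distinct simple
$\CH_c$-modules. As $\KZ$ is exact, these classes are the columns of the
decomposition matrix.
\end{proof}

For example, take $W$ of type $B_2$ and $c=1/2$. The character $V$ is alone
in its block. On the four linear characters, $M-2$ is the adjacency matrix of
a square, so $M$ has the eigenvalues $0,2,2,4$. These characters thus form a
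block of defect $2$, with one simple $\CH_c$-module and one
finite-dimensional simple $\bH_c$-module.

\subsection*{The Coxeter block}
Let $W\ne1$ be irreducible, not necessarily spetsial or well-generated, and
let $h=\cox_V=\frac1n\sum_He_H$. For a well-generated group $h$ is the largest
degree. By a theorem of Steinberg the $\Lambda^kV$, for $0\le k\le n$, are
irreducible and distinct. The following is the statement for which Michel
asks a conceptual proof. It was checked case by case for Weyl groups in
\cite[Theorem 6.6]{BGK} as regards the blocks, and for spetsial groups in
\cite{Mic} as regards the degrees.

\begin{proposition}\label{Coxeter}
Take for $c$ the constant $-1/h$, so that $q=\exp(2i\pi/h)$. The
$\Lambda^kV$ have defect $1$ and form one block. All other characters have
defect $0$, and
$$\Deg\chi=\begin{cases}(-1)^k&\text{if $\chi=\Lambda^kV$,}\\
0&\text{otherwise.}\end{cases}$$
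\end{proposition}
\begin{proof}
For a real constant $c$, replacing $c$ by $-c$ and each $\chi$ by
$\overline\chi$ preserves $M$. By Theorem \ref{product} it conjugates the
Schur elements. So we may prove the statement for $c=1/h$, with $V^*$ in
place of $V$.

For this parameter \eqref{relation} holds with $x=y=0$ and $s=1$. So
$L(\Idch)$ has dimension $1$, and by \eqref{character} its class is
$\omega=\sum_k(-1)^k\Lambda^kV^*$. Let us show that it is the only small
simple module.

Let $L$ be one. Its restriction at a generic point of its support is a
nonzero finite-dimensional module $X$ for a nontrivial parabolic subgroup
\cite[\S3]{BE}. Let $W'$ be an irreducible factor of this subgroup, with
reflection representation $V'\subset V$ of dimension $n'$, and put
$h'=\cox_{V'}$. The trace on $X$ of $\sum_i[y_i,x_i]$, for dual bases of $V'$
and $V'^*$, is zero. This gives
$$hn'\dim X=\sum_{s\in\refl(W')}(1-\det(s)\inv)\tr(s\mid X)
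\le\sum_{W_H\subset W'}e_H\dim X^{W_H}\le h'n'\dim X.$$
On the other hand $\sum_{s\in W_H}(1-s)$ is $e_H$ times the orthogonal
projection $\mathrm{pr}_H$ on the root line of $H$. So for a unit vector
$v\in V'$ we have
$h-h'=\sum_{W_H\not\subset W'}e_H\|\mathrm{pr}_Hv\|^2$. It follows that
$h=h'$ and that $V'$ is stable by $W$. Thus $W'=W$ and $X=L$. The
inequalities are equalities, so $W$ acts trivially on $L$, and $L=L(\Idch)$.

Hence $F=\BC\omega$, and by Proposition \ref{quotient} the symmetric matrix
$A$ equals $\beta\,\omega\,{}^t\omega$ for some scalar $\beta$. The diagonal
of $A$ is $D$. So the $\Lambda^kV^*$ have defect $\beta$, and the other
characters have defect $0$. Since $M\omega=0$ by Proposition \ref{finite},
computing $A\omega$ in two ways gives $\beta(n+1)=\beta+n$, that is
$\beta=1$. The assertion on the block follows from Theorem \ref{matrix}(a).

Finally, let $t$ tend to $0$ in the identity
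$S_\Idch\tau=\sum_\chi\Deg(\chi)\chi_{(1+t)c}$. The left-hand side tends to
$0$. So the value of $\sum_\chi\Deg(\chi)\chi$ at $c$ lies in the kernel of
the decomposition map, which is $F$. Its coefficient on $\Idch$ is $1$, so it
equals $\omega$.
\end{proof}

Let $f$ be the truncated Fourier transform of \cite{Mic}. For Weyl groups,
and for spetses under the axioms used there, the value of $f(\chi)$ at an
element which is regular for the eigenvalue $\zeta$ is the value of
$\Deg\chi$ at $q=\zeta$. Theorem \ref{product} thus gives $f(\chi)$ in closed
form on all regular elements, and Proposition \ref{Coxeter} is the case of a
Coxeter element. Our method does not reach the other classes.

\begin{question}
Is there a similar formula, in terms of the $\cox_\psi$ and the $p_m$, for
the values of $f(\chi)$ on elements which are not regular?
\end{question}

\end{document}
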